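\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\wt}{\widetilde}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\title[The polyharmonic operator with data on one patch]{Local data on an arbitrary boundary patch for the polyharmonic operator with anisotropic perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the operator $(-\Delta)^m$, perturbed by smooth tensor fields and a bounded potential, on a bounded domain of dimension at least three. We prove that perturbations of order at most $m$ are determined by the Dirichlet-to-Neumann map with input and output on the same, arbitrarily small, open part of the boundary. There is no condition on the shape of the inaccessible part, on the isotropy of the tensors, or on their values near the boundary. Partially isotropic terms of order up to $2m-2$ are determined as well. If a term of order $2m-1$ is allowed, the operator is determined up to conjugation by a function.
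\end{abstract}

\subjclass[2020]{Primary 35R30, 31B20, 31B30, 35J40.}
\keywords{Calder\'on problem, local data, polyharmonic operator, anisotropic perturbation, Green kernel.}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$, $n\geq3$, be a bounded connected open set with smooth boundary, and let $m\geq1$. This article concerns the operator
\begin{equation}\label{operator}
\Lc(x,D)=(-\Delta)^m+\sum_{j=1}^{2m-1}\ \sum_{i_1,\dots,i_j=1}^n A^j_{i_1\cdots i_j}(x)D_{i_1}\cdots D_{i_j}+q(x).
\end{equation}
Here $D=-\I\partial$, each $A^j$ is a complex symmetric $j$-tensor field with components in $C^\infty(\overline\Omega)$, and $q\in L^\infty(\Omega,\C)$. We recover the coefficients from measurements on an arbitrary non-empty open set $\Gamma\subset\partial\Omega$.

Problems of this kind go back to Calder\'on \cite{Cal} and to the uniqueness theorem of Sylvester and Uhlmann \cite{SU}. For $m\geq2$, Krupchyk, Lassas and Uhlmann \cite{KLU12,KLU14} determined first order perturbations. Second order tensors were treated by Bhattacharyya and Ghosh \cite{BG19,BG22}. Bhattacharyya, Krishnan and Sahoo \cite{BKS} reached order $m$, with an isotropy condition on $A^m$. Brown, Faraco and Gauthier \cite{BFG} allow non-smooth coefficients of order below $m/2$ with full data, and Sahoo and Salo \cite{SS} study the linearized full data problem up to order $2m-1$.

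We now describe the measurements. The Navier data of $u\in H^{2m}(\Omega)$ are the traces of $u,(-\Delta)u,\dots,(-\Delta)^{m-1}u$ on $\partial\Omega$. Let $\mathcal D(\Omega)$ be the subspace of $H^{2m}(\Omega)$ on which they vanish. Then $\Lc:\mathcal D(\Omega)\to L^2(\Omega)$ is a compact perturbation of an isomorphism.

\begin{assumption}\label{as1}
The operator $\Lc:\mathcal D(\Omega)\to L^2(\Omega)$ is injective.
\end{assumption}

Under this assumption, each $f\in\prod_{k=0}^{m-1}H^{2m-2k-\frac12}(\partial\Omega)$ is the Navier data of exactly one solution $u_f\in H^{2m}(\Omega)$ of $\Lc u=0$. The partial Dirichlet-to-Neumann (D-N) map is
\[
\mathcal N_\Gamma(f)=\big(\partial_\nu u_f|_\Gamma,\ \partial_\nu(-\Delta)u_f|_\Gamma,\dots,\partial_\nu(-\Delta)^{m-1}u_f|_\Gamma\big),\qquad \supp f\subset\Gamma,
\]
where $\nu$ is the outward unit normal.

\subsection{Statement of the main result}
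As in \cite{Sha}, $i_\delta$ denotes symmetric multiplication by the Kronecker tensor. If a symmetric tensor is identified with a homogeneous polynomial in $\xi$, then $i_\delta$ is multiplication by $|\xi|^2=\xi_1^2+\dots+\xi_n^2$.

\begin{definition}
A symmetric $j$-tensor field $A^j$ is $k$-fold partially isotropic if $A^j=i_\delta^k\overline A{}^{\,j-2k}$ for a symmetric $(j-2k)$-tensor field $\overline A{}^{\,j-2k}$.
\end{definition}

The following assumption puts no restriction on $A^1,\dots,A^m$.

\begin{assumption}\label{as2}
For $m<j\leq2m-1$, the field $A^j$ is $(j-m)$-fold partially isotropic.
\end{assumption}

\begin{theorem}\label{main}
Let $\Omega\subset\R^n$, $n\geq3$, be a bounded connected open set with smooth boundary, and let $\Gamma\subset\partial\Omega$ be non-empty and open. Let $\Lc$ and $\wt\Lc$ be operators of the form \eqref{operator}, with coefficients $A^j,\wt A^j\in C^\infty(\overline\Omega)$ and $q,\wt q\in L^\infty(\Omega)$, which satisfy Assumptions \ref{as1} and \ref{as2}. If $\mathcal N_\Gamma=\wt{\mathcal N}_\Gamma$, then there is a nowhere vanishing $t\in C^\infty(\overline\Omega)$ such that
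\[
\wt\Lc=t\,\Lc\,t^{-1}\quad\text{in }\Omega.
\]
If moreover $A^{2m-1}=\wt A^{2m-1}$, in particular if both perturbations have order at most $2m-2$, then
\[
A^j=\wt A^j\ \text{ on }\overline\Omega\ \text{ for all }j,\qquad q=\wt q\ \text{ a.e. in }\Omega.
\]
\end{theorem}

The function $t$ cannot be avoided at order $2m-1$. Indeed, for $\varphi\in C_c^\infty(\Omega)$ the operator $e^{\varphi}\Lc e^{-\varphi}$ satisfies both assumptions and has the same D-N map as $\Lc$.

The closest earlier theorem for \eqref{operator} is due to Bhattacharyya and Kumar \cite{BK}. They prove uniqueness for $m\geq2$ and perturbations of order at most $m$ under three hypotheses: $\Omega$ lies in a half-space whose boundary contains $\partial\Omega\setminus\Gamma$, the field $A^m$ is of the form $i_\delta\overline A{}^{\,m-2}$, and all $A^j$ have compact support in $\Omega$. Theorem \ref{main} removes all three and raises the order of the perturbation. The proof in \cite{BK}, like that of Yang \cite{Yang} for the biharmonic operator, uses Isakov's reflection \cite{Isa}. The partial data results \cite{KLU12,BKS} follow Kenig, Sj\"ostrand and Uhlmann \cite{KSU}, and their measurement sets are dictated by the geometry of $\Omega$. On arbitrary sets, the biharmonic problem has been studied after linearization \cite{AJS}, and for first order perturbations known near $\partial\Omega$ \cite{LS}. We do not treat tensors of order above $m$ which violate Assumption \ref{as2}.

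For second order operators, Uhlmann and Wang \cite{UW} determine a potential near the measured set in dimension three. Two recent preprints of OpenAI determine a smooth metric \cite{OA1}, and a smooth metric together with a smooth unitary connection of rank two \cite{OA2}, from an arbitrary patch. See also \cite{CLLT} for metrics with a potential. Our main interest is $m\geq2$. We include $m=1$, with a bounded complex potential, because the proof is the same.

The overall scheme of our proof is that of \cite{OA1,OA2}. One attaches a cap to $\Gamma$ and forms a mixed Green kernel, which solves one equation in $x$ and the other in $y$. The kernel is continued by means of common orthogonal bases, a method with antecedents in \cite{Zer}. Its flux through shrinking spheres transfers solutions of one equation to the other, and is estimated by comparing operators that raise and lower the degree of spherical harmonics. The theorems of \cite{OA1,OA2} do not apply here, however. The equation $\Lc u=0$ embeds in a second order system, but this system is not self-adjoint and has a merely bounded coefficient. It also has more solutions than the equation, so its Cauchy data are not given.

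We therefore prove a continuation theorem, Theorem \ref{cont}, for any kernel that solves two such systems. It need not be a Green kernel, and the conclusion is that the order of its singularity on the diagonal is preserved. We combine this with a filtration of differential operators in which $\partial_j$ and $\Delta$ both have weight one. The filtration gives the boundary determination, and it shows that the transfer is multiplication by a function. No result of \cite{OA1,OA2} is assumed.

Section \ref{prelim} contains the reduction to systems and the proof of Theorem \ref{cont}. Theorem \ref{main} is proved in Section \ref{proof}.

\section{Preliminary results}\label{prelim}

\subsection{Reduction to second order systems}
For $w\geq0$ let
\[
\Wc_w=\operatorname{span}\{\xi^\alpha|\xi|^{2k}:|\alpha|+k\leq w\}.
\]
This space is stable under differentiation in $\xi$. A homogeneous polynomial of degree $j>w$ belongs to $\Wc_w$ if and only if it is divisible by $|\xi|^{2(j-w)}$. Since $|\xi|^2$ is irreducible,
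\begin{equation}\label{cancel}
\xi_1p\in\Wc_{w+1}\quad\Longrightarrow\quad p\in\Wc_w.
\end{equation}

\begin{definition}
An operator $L=\Delta^m+\sum_{j=0}^{2m-1}p_j(x,\partial)$ on an open set $O$ is admissible if each $p_j(x,\cdot)$ is homogeneous of degree $j$, belongs to $\Wc_m$, and has coefficients in $W^{j,\infty}(O)$.
\end{definition}

By Assumption \ref{as2}, $(-1)^m\Lc$ is admissible. By Leibniz' rule, the transpose $L^t$ of an admissible operator is admissible. Elliptic regularity shows that $L^2_{\rm loc}$ solutions of $Lu=0$ belong to $W^{2m,p}_{\rm loc}$ for all $p<\infty$, and hence to $C^{2m-1}$.

By a \emph{system} we mean an operator
\[
\mathcal P=\Delta+\sum_{j=1}^nF_j(x)\partial_j+F_0(x)
\]
on $\C^d$-valued functions, where the matrices $F_1,\dots,F_n$ are Lipschitz and $F_0$ is bounded. Its solutions belong to $W^{2,p}_{\rm loc}$ and satisfy the usual interior $C^1$ estimates. They have unique continuation from open sets, by Proposition \ref{carleman} below. Put
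\[
Ju=(\partial^\alpha\Delta^ku)_{|\alpha|+k\leq m-1}.
\]

\begin{lemma}\label{system}
Let $L$ be admissible. There is a system $\mathcal P_L$ such that \textup{(a)} and \textup{(b)} hold.
\begin{enumerate}
\item[(a)] If $Lu=0$, then $\mathcal P_LJu=0$. In particular $L$ has unique continuation.
\item[(b)] Let $\mathbf v=(v_{\alpha,k})$ solve $\mathcal P_L\mathbf v=0$ on a connected open set, and let $\mathbf v=Jv_{0,0}$ on a non-empty open subset. Then $\mathbf v=Jv_{0,0}$ and $Lv_{0,0}=0$ everywhere.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(c)] near each point there are solutions of $Lu=0$ with any prescribed Taylor polynomial of degree $2m-1$ at that point.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\leq m-2$ take the equations $\Delta v_{0,k}=v_{0,k+1}$ and, if $\alpha\neq0$, $\Delta v_{\alpha,k}=\partial_jv_{\alpha-e_j,k+1}$, where $j$ is the first index with $\alpha_j>0$. The last equation is $Lu=0$, with $\Delta^mu$ written as $\Delta v_{0,m-1}$. Each lower order term of $Lu$ is either a component of $Ju$ with a bounded coefficient, or a first derivative of a component with a Lipschitz coefficient. This proves (a).

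For (b) we show that $v_{\alpha,k}=\partial^\alpha v_{0,k}$ by downward induction on $k$. For $k=m-1$ there is nothing to prove. If it holds for $k+1$, then $v_{\alpha,k}-\partial^\alpha v_{0,k}$ is a harmonic distribution which vanishes on an open set, so it is zero. Since $v_{0,k}=\Delta^kv_{0,0}$, (b) follows.

For (c), dilate a ball of radius $r$ about the point to the unit ball. The lower order coefficients become $O(r)$. A Neumann series in $W^{2m,p}$, $p>n$, corrects each polynomial $h$ of degree at most $2m-1$ to a solution $h+O(r)$, linearly in $h$. For small $r$ the map from $h$ to the Taylor polynomial of this solution is invertible.
\end{proof}

Fix two systems $\mathcal P$ and $\mathcal Q$. Following \cite{OA1}, a continuous function $K(x,y)$ with values in $\C^d\otimes\C^d$ is a \emph{product solution} if $\mathcal P_xK=0$ for each $y$ and $\mathcal Q_yK=0$ for each $x$. Here $\mathcal P$ acts on the first factor and $\mathcal Q$ on the second. Difference quotients and interior estimates show that $\nabla_yK$ solves the first equation, that $\nabla_xK$ solves the second, and that $\nabla_x\nabla_yK$ is continuous. Interior estimates and unique continuation hold for product solutions, by applying them in each variable in turn.

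Write $O^{(2)}=\{(x,y)\in O\times O:x\neq y\}$. We say that $K$ has \emph{order at most $\mu$ on $O$} if $|x-y|^{n-2+\mu}|K(x,y)|$ is bounded on $S^{(2)}$ for every compact $S\subset O$.

\begin{theorem}\label{cont}
Let $\mathcal P,\mathcal Q$ be systems on an open set $O\subset\R^n$, $n\geq3$. Let $B_*\subset O$ be an open ball, $x_0\in O\cap\partial B_*$, and $l_0\geq0$ an integer. Let $K$ be a product solution on
\[
\{(x,y)\in O^{(2)}:x\in B_*\text{ or }y\in B_*\}
\]
of order at most $l_0+\frac12$ on $B_*$. Then there are a ball $B$ centred at $x_0$ and a product solution on $B^{(2)}$, of order at most $l_0+\frac12$ on $B$, which agrees with $K$ where both are defined.
\end{theorem}

The rest of this section proves Theorem \ref{cont}. Conformal changes of variables preserve the class of systems and the notion of order. We invert in $\partial B_*$ and apply a similarity. We may then assume that $x_0=0$ and that $K$ is given on $\mathcal V_0=\mathcal C^{(2)}\setminus(\Sigma\times\Sigma)$, where
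\[
\mathcal C=\{|x'|<1,\ |x_n|<1\},\qquad \Sigma=\mathcal C\cap\{|x-R_0e_n|\leq R_0\},\qquad R_0\geq2.
\]
Note that $x_n\geq|x|^2/(2R_0)$ on $\Sigma$.

\subsection{Interior Carleman estimates and continuation}
We call a smooth real function $\phi$ a \emph{Carleman weight} at a point if, at that point, $\nabla\phi\neq0$ and the trace $\tr_\Pi\phi''$ is positive on every two-plane $\Pi$ containing $\nabla\phi$. This is H\"ormander's bracket condition for $\Delta$.

\begin{proposition}[{\cite[Section 8.3]{Hor}}]\label{carleman}
Let $\phi$ be a Carleman weight at a point. For all $u\in H^2$ supported in a fixed small neighbourhood of the point and all large $\tau$,
\[
\tau^3\|e^{\tau\phi}u\|_{L^2}^2+\tau\|e^{\tau\phi}\nabla u\|_{L^2}^2\leq C\|e^{\tau\phi}\Delta u\|_{L^2}^2.
\]
\end{proposition}

Lower order terms are absorbed for large $\tau$, so $\Delta$ may be replaced by any system. The next lemma is a form of the product continuation of \cite[Section 3]{OA1}.

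\begin{lemma}\label{local}
Let $\phi_1,\phi_2$ be Carleman weights at $x^0,y^0$ which vanish at these points. Let $K$ be a product solution on the part of a neighbourhood of $(x^0,y^0)$ where $\phi_1(x)+\phi_2(y)>0$. Then there is a product solution on a smaller full neighbourhood which equals $K$ where $\phi_1(x)+\phi_2(y)>0$.
\end{lemma}

\begin{proof}
Take coordinates $(s,z)$ centred at $x^0$ with $s=\phi_1$. Fix small $\eta,R>0$ such that Proposition \ref{carleman} holds for $\varphi=s-\eta(s^2+|z|^2)$ on $\{|s|,|z|<R\}$. Let $0<\epsilon\ll\eta R^2$, put $\sigma=\eta\epsilon^2/10$, and set
\begin{align*}
U_1&=\{-\epsilon<s<2\epsilon,\ |z|<R\},\\
U_1^+&=\{\epsilon+\sigma<s<\epsilon+2\sigma,\ |z|<R/2\},\\
U_1^0&=\{-\sigma/2<s<\epsilon+2\sigma,\ |z|<\sigma\}.
\end{align*}
Choose a cutoff supported in $\{-\epsilon<s<\epsilon+2\sigma,\ |z|<R/2\}$ and equal to one near $\{-\epsilon+\sigma\leq s\leq\epsilon+\sigma,\ |z|\leq R/4\}$. Its gradient is supported in a compact subset of $U_1^+\cup(U_1\cap\{\varphi<-\epsilon-2\sigma\})$. Also $\varphi<\epsilon-2\sigma$ on $U_1^+$ and $\varphi>-\sigma$ on $U_1^0$. The Carleman and interior estimates therefore give, in $L^2$ norms,
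\begin{equation}\label{interp}
\|u\|_{U_1^0}\leq C\big(e^{(\epsilon-\sigma)\tau}\|u\|_{U_1^+}+e^{-(\epsilon+\sigma)\tau}\|u\|_{U_1}\big),\qquad\tau\geq0,
\end{equation}
whenever $\mathcal Pu=0$ in $U_1$. Define $U_2,U_2^+,U_2^0$ near $y^0$ in the same way, with the same constants. Then $K$ is bounded on $(U_1\times U_2^+)\cup(U_1^+\times U_2)$.

Consider the restriction of $L^2$ solutions from $U_1$ to $U_1^+$. It is injective by unique continuation. Restriction to a relatively compact subset maps $L^2$ solutions into $L^\infty$, so it is Hilbert--Schmidt, and our map is a product of arbitrarily many such restrictions. Hence the $L^2$ solutions on $U_1$ have an orthonormal basis $u_j$ which is orthogonal on $U_1^+$, and the numbers $\lambda_j=\|u_j\|_{U_1^+}\in(0,1]$ satisfy $\sum\lambda_j^p<\infty$ for every $p>0$.

Put $v_j(y)=\lambda_j^{-2}(K(\cdot,y),u_j)_{L^2(U_1^+)}$, pairing in the first factor. Then $\mathcal Qv_j=0$ in $U_2$ and $\|v_j\|_{U_2}\leq C/\lambda_j$. For $y\in U_2^+$ the $v_j(y)$ are the coefficients of $K(\cdot,y)$ in the basis, so $\|v_j\|_{U_2^+}\leq C$. Apply \eqref{interp} with $e^{-2\epsilon\tau}=\lambda_j$ to $u_j$, and its analogue to $\lambda_jv_j$. This gives
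\[
\|u_j\|_{U_1^0}\|v_j\|_{U_2^0}\leq C\lambda_j^{\sigma/\epsilon}.
\]
Thus $\sum u_j(x)\otimes v_j(y)$ converges to a product solution on $U_1^0\times U_2^0$, which equals $K$ for $y\in U_2^+$. The part of $U_1^0\times U_2^0$ where $\phi_1+\phi_2>0$ is convex in our coordinates, and unique continuation completes the proof.
\end{proof}

Put $\mathbf e=(e_n,e_n)$. Call an open subset of $\mathcal C^{(2)}$ a \emph{lower set} if, with a point $p$, it contains all points $p-s\mathbf e\in\mathcal C^{(2)}$ with $s\geq0$. The set $\mathcal V_0$ is lower, and every such ray meets it. By unique continuation, any two extensions of $K$ to lower sets containing $\mathcal V_0$ agree on the intersection. So there is a largest lower set $\mathcal V\supset\mathcal V_0$ to which $K$ extends as a product solution. Let
\[
Z=\mathcal C^{(2)}\setminus\mathcal V\subset\Sigma\times\Sigma.
\]

\begin{lemma}\label{nomax}
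Let $p=(x^0,y^0)\in Z$, and let $\phi_1,\phi_2$ be Carleman weights at $x^0,y^0$ with $\partial_n\phi_1(x^0)+\partial_n\phi_2(y^0)<0$. Then $\phi_1(x)+\phi_2(y)$, restricted to $Z$, has no local maximum at $p$.
\end{lemma}

\begin{proof}
Suppose that it has, and normalize $\phi_1(x^0)=\phi_2(y^0)=0$. Near $p$ the set $\{\phi_1+\phi_2>0\}$ lies in $\mathcal V$, so Lemma \ref{local} gives an extension $K'$ near $p$. Choose a small $s_0>0$ and then a small ball $\mathcal B$ about $p$, so that $\mathcal B-s_0\mathbf e\subset\{\phi_1+\phi_2>0\}$. Let $\mathcal V'$ be the union of the balls $\mathcal B-s\mathbf e$, $0\leq s\leq s_0$. Then $\mathcal V\cup\mathcal V'$ is a lower set. Each point of $\mathcal V\cap\mathcal V'$ is joined to $\mathcal B-s_0\mathbf e$ by a segment in $\mathcal V\cap\mathcal V'$, so $K'=K$ on this intersection. This contradicts the maximality of $\mathcal V$.
\end{proof}

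\begin{lemma}\label{tube}
There is a constant $C_1\geq2$, and for each $R\geq1$ there is $\kappa_R>0$, with the following property. Let $p=(x^0,y^0)\in Z$, and let $f$ be smooth near $y_n^0$, with $f=|x^0-y^0|$ and $f'>0$ at $y_n^0$. Evaluating at $y_n^0$, put
\[
e=\frac{x^0-y^0}{|x^0-y^0|},\qquad a=f'e_n,\qquad\kappa=\frac{ff''}{(f')^2}.
\]
Assume one of the conditions
\begin{enumerate}
\item[(i)] $|a|\leq R$, $1+a\cdot e\geq1/R$ and $\kappa\leq\kappa_R$;
\item[(ii)] $|a|\leq1/C_1$ and $\kappa\leq1-C_1|a|$.
\end{enumerate}
Then every neighbourhood of $p$ contains points of $Z$ with $|x-y|>f(y_n)$.
\end{lemma}

\begin{proof}
Dilations do not change $a$ and $\kappa$, so we may assume $|x^0-y^0|=1$. Write $X=X_ee+X^\perp$ with $X^\perp\perp e$, and put $b=e+a$. The function $\rho=|x-y|-f(y_n)$ has at $p$ the differential $X_e-b\cdot Y$ and the Hessian
\[
\rho''(X,Y)=|X^\perp-Y^\perp|^2-\kappa(a\cdot Y)^2.
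\]
For $0<\theta\leq1$ with $\theta|a|\leq\frac12$, define
\[
Q_1(X)=\theta\big(a_e|X^\perp|^2-a_eX_e^2-2X_e\,a^\perp\cdot X^\perp\big).
\]
This form has trace zero on every plane containing $e$. On $\ker\D\rho$ we have $X=SY+w$, where $SY=(b\cdot Y)e+Y^\perp$ and $w\perp e$. With $MY=a_eY^\perp-(b\cdot Y)a^\perp$, completing the square gives
\begin{gather}
\rho''(X,Y)-Q_1(X)-Q_2(Y)=(1-\theta a_e)\Big|w-\frac{\theta MY}{1-\theta a_e}\Big|^2,\label{square}\\
Q_2(Y):=-Q_1(SY)-\frac{\theta^2|MY|^2}{1-\theta a_e}-\kappa(a\cdot Y)^2.\notag
\end{gather}

Let $\Pi$ be a plane with orthonormal basis $Y_1=b/|b|$, $Y_2$, and let $\pi$ be the projection onto $\Pi$. Since $(1-\pi)e=-(1-\pi)a$, we have $|Y_1^\perp|^2+|Y_2^\perp|^2=1+|(1-\pi)a|^2$. Using $|b|^2=1+2a_e+|a|^2$, we get
\[
-\sum_{i=1}^2Q_1(SY_i)=\theta\big(a_e|b|^2+2|a^\perp|^2-a_e-a_e|(1-\pi)a|^2\big)=\theta\big(2|a|^2+a_e|\pi a|^2\big).
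\]
Also $MY_1=(a_e/|b|-|b|)a^\perp$ and $|MY_2|\leq|a_e|$. Therefore
\[
\frac{\tr_\Pi Q_2}{|a|^2}\geq\theta\big(2+\min(a_e,0)\big)-\frac{\theta^2}{1-\theta a_e}\max\Big\{1,\Big(|b|-\frac{a_e}{|b|}\Big)^2\Big\}-\kappa.
\]
In case (i), $a_e>-1$ and $1/R\leq|b|\leq1+R$. For a small $\theta=\theta(R)$ the right side is at least $\theta/2-\kappa$, and we take $\kappa_R=\theta/4$. In case (ii) take $\theta=1$. For $|a|\leq\frac12$ the right side is at least $1-C|a|-\kappa$, and we take $C_1>C$. In both cases $\tr_\Pi Q_2>0$.

Replace $Q_1$ by $Q_1+\epsilon|X|^2$ and $Q_2$ by $Q_2-\epsilon'|Y|^2$, where $0<\epsilon\ll\epsilon'\ll1$. With $X=x-x^0$ and $Y=y-y^0$, the functions
\[
\phi_1=X_e+\tfrac12Q_1(X),\qquad\phi_2=-b\cdot Y+\tfrac12Q_2(Y)
\]
are now Carleman weights at $x^0,y^0$. Their sum $\Phi$ has the same differential as $\rho$ at $p$, and by \eqref{square} the Hessian of $\rho-\Phi$ is positive definite on $\ker\D\Phi$. Hence $\rho\geq\Phi-C\Phi^2$ near $p$ for a large $C$, so that $\rho\leq0$ implies $\Phi\leq0$ there. Since $\D\Phi(\mathbf e)=-f'<0$, the claim follows from Lemma \ref{nomax}.
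\end{proof}

\begin{proposition}\label{extension}
The set $\mathcal V$ contains $B^{(2)}$ for some ball $B$ centred at $0$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We show that, for some $C_0\geq1$,
\begin{equation}\label{cone}
|x-y|\leq C_0\min(x_n,y_n)\quad\text{on }Z\cap\{|x|,|y|\leq1/10\}.
\end{equation}
Let $S_1=\{\frac12\leq|x|\leq2,\ x_n\geq0\}$ and $S_2=\{|y|\leq\frac14,\ y_n\geq0\}$, and put
\[
\chi(x)=\frac{x_1}{|x|+x_n}-12(|x|-1)^2,\quad\phi_1=e^{M\chi},\quad\phi_2(y)=\Lambda\big(|y+e_n|^{-1}-1\big).
\]
The first term of $\chi$ is a stereographic coordinate of $x/|x|$, so $\chi$ has no critical point in $S_1$. Thus $\phi_1$ is a Carleman weight on $S_1$ for large $M$. On $S_1$ we have $\phi_1\geq e^{-M}$ where $|x|=1$, and $\phi_1\leq e^{-2M}$ where $|x|\in\{\frac12,2\}$. The function $\phi_2$ is a non-positive Carleman weight on $S_2$. Fix $\Lambda$ so large that $\partial_n\phi_1+\partial_n\phi_2<0$ on $S_1\times S_2$, and $\phi_1+\phi_2<0$ where $|y|=\frac14$.

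Let $(x^0,y^0)$ belong to the set in \eqref{cone}, with $y_n^0/|x^0-y^0|$ small. Move the origin to $y^0-y_n^0e_n$ and dilate so that $|x^0|=1$. Then $S_1$ and $S_2$ lie in the image of $\mathcal C$, and $|y^0|$ is small. If the ratio is below a fixed constant, then $\phi_1(x^0)+\phi_2(y^0)>e^{-2M}$. The maximum of $\phi_1+\phi_2$ on the compact set $Z\cap(S_1\times S_2)$ is then attained where $\frac12<|x|<2$ and $|y|<\frac14$. Since $x_n,y_n\geq0$ on $Z$, it is a local maximum on $Z$, contrary to Lemma \ref{nomax}. The same argument applies with $x$ and $y$ interchanged, and \eqref{cone} follows.

\textbf{Step 2.} By \eqref{cone} and the shape of $\Sigma$, we can fix $h_0>0$ such that
\[
Z_0:=Z\cap\{|x|,|y|\leq1/10,\ y_n\leq h_0\}\subset\{|x|,|y|<1/20\}.
\]
We may assume that $Z_0\neq\emptyset$. Let $R=2(1+C_0)$ and $\epsilon=\min(\kappa_R,1/(2C_0))$. For $\eta>0$, the function $|x-y|(y_n+\eta)^{-1-\epsilon}$ attains a maximum $s>0$ on $Z_0$. At a maximum point take $f(y_n)=s(y_n+\eta)^{1+\epsilon}$. Then $\kappa<\epsilon$, and \eqref{cone} gives $|a|\leq2C_0$ and $x_n\geq y_n/(1+C_0)$. Hence
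\[
1+a\cdot e=1+(1+\epsilon)\frac{x_n-y_n}{y_n+\eta}\geq1-\frac{(1+\epsilon)C_0}{1+C_0}\geq\frac1R.
\]
By Lemma \ref{tube}(i) the maximum point must have $y_n=h_0$, so $s\leq C_0h_0^{-\epsilon}$. Letting $\eta\to0$, we get $|x-y|\leq C_0h_0^{-\epsilon}y_n^{1+\epsilon}$ on $Z_0$.

\textbf{Step 3.} By Step 2 there is $h_1\in(0,h_0]$ such that $C_1|x-y|\leq h_1/2$ on $Z_1=Z_0\cap\{y_n\leq h_1\}$. If $Z_1\neq\emptyset$, then for $\eta>0$ the function
\[
\eta\log|x-y|+C_1|x-y|-y_n
\]
attains a maximum on $Z_1$. Its level sets have the form $|x-y|=f(y_n)$, with $f'=(\eta/f+C_1)^{-1}$ and $\kappa=1-C_1f'$. By Lemma \ref{tube}(ii) the maximum point has $y_n=h_1$, so the maximum is at most $-h_1/2$. Letting $\eta\to0$, we get $y_n\geq h_1/2$ on $Z_1$. Thus $Z$ avoids a neighbourhood of $(0,0)$.
\end{proof}

\subsection{Moments on spheres}
Let $\mathcal H_l$ be the space of spherical harmonics of degree $l$ on $\mathbb S^{n-1}$, identified with homogeneous harmonic polynomials. Let $N$ act on $\mathcal H_l$ as multiplication by $l$, and put
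\[
\gamma=2N+n-2,\qquad\|b\|_s=\|\gamma^sb\|_{L^2(\mathbb S^{n-1})}.
\]
Since $n\geq3$, this is a norm on $H^s(\mathbb S^{n-1})$. Multiplication by $\omega_j$ splits as $\omega_j^++\omega_j^-$, where $\omega_j^\pm:\mathcal H_l\to\mathcal H_{l\pm1}$. On harmonic polynomials $\partial_j=\omega_j^-\gamma$. The transposes $P_j=\gamma\omega_j^+$ therefore commute and satisfy $\sum P_j^2=0$.

For a function $v$ on a punctured ball about $y$, put $v_r(\omega)=v(y+r\omega)$ and
\[
\beta_r[v]=r^{n-2}(r\partial_r-N)v_r.
\]
For every harmonic polynomial $h$,
\begin{equation}\label{flux}
\int_{\mathbb S^{n-1}}\beta_r[v]\,h_r\,\D\omega=\int_{|x-y|=r}(h\partial_rv-v\partial_rh)\,\D S.
\end{equation}
The polar form $r^2\Delta=(r\partial_r+N+n-2)(r\partial_r-N)$ gives
\begin{equation}\label{ode}
(r\partial_r+N)\beta_r[v]=r^n(\Delta v)_r.
\end{equation}
The \emph{size} of a system is $\sum_{j\geq1}\|F_j\|_{W^{1,\infty}}+\|F_0\|_{L^\infty}$. We fix a Borel representative of $F_0$ with the same bound, and use the equation to define $\Delta v$ pointwise for solutions $v$.

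\begin{lemma}\label{radial}
Let $\mathcal P$ have sufficiently small size $\epsilon$ on $B(y,2)$, and let $\mathcal Pv=0$ in $B(y,2)\setminus\{y\}$. Put $E_s(r)=\|r\partial_rv_r\|_s+\|v_r\|_{s+1}$. For $s\in\{0,-1\}$ and $0<\rho\leq r\leq1$,
\[
r\|(\Delta v)_r\|_s\leq C\epsilon E_s(r),\qquad E_s(r)\leq C\rho^{2-n}\|\beta_\rho[v]\|_s+CE_0(1).
\]
\end{lemma}

\begin{proof}
Lipschitz functions are multipliers on $H^s(\mathbb S^{n-1})$, and $\|(F_0v)_r\|_s\leq\epsilon\|v_r\|_0$. This gives the first estimate. Put $p=(r\partial_r-N)v_r$ and $w=(r\partial_r+N+n-2)v_r$. Since $w-p=\gamma v_r$, the quantity $E_s$ is comparable to $\|p\|_s+\|w\|_s$. We have
\[
(r\partial_r+N+n-2)p=(r\partial_r-N)w=r^2(\Delta v)_r.
\]
Integrate the equation for $p$ outwards from $\rho$, and that for $w$ inwards from $1$. Both propagators are contractions, so
\[
\sup_{[\rho,1]}E_s\leq C\|p(\rho)\|_s+C\|w(1)\|_s+C\epsilon\sup_{[\rho,1]}E_s.
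\]
The last term is absorbed.
\end{proof}

By Proposition \ref{extension} and a dilation, we may assume that $K$ is a product solution on $B(0,4)^{(2)}$, and that both systems have size at most $\epsilon$ on $B(0,4)$. The number $\epsilon$ will be fixed below, depending only on $n$ and $d$. We keep the notation $\Sigma$ for the dilated set.

Let $f=e^{-\psi}\leq1$ be smooth, with $|\nabla f|<1$. For $|y|<1$ define
\[
b(y)=\beta_{f(y)}[K(\cdot,y)],\qquad c_j(y)=\beta_{f(y)}[\partial_{y_j}K(\cdot,y)],
\]
and let $\mathsf D_j=\partial_{y_j}-(\partial_j\psi)N+f^{-1}P_j$. Equations for functions of $(y,\omega)$ are understood degree by degree, in the sense of distributions in $y$.

\begin{lemma}\label{moments}
We have
\begin{equation}\label{eqs}
\mathsf D_jb=c_j+g_j\quad(1\leq j\leq n),\qquad\sum_j\mathsf D_jc_j=g_0,
\end{equation}
where $c=(c_1,\dots,c_n)$ and $g=(g_1,\dots,g_n)$ satisfy
\begin{equation}\label{errors}
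\|g\|_0\leq C\epsilon\|b\|_0+C_K,\qquad\|g_0\|_{-1}\leq C\epsilon(\|b\|_0+\|c\|_{-1})+C_K.
\end{equation}
Here $C$ depends only on $n$ and $d$, and $C_K$ is independent of $y$ and $f$.
\end{lemma}

\begin{proof}
Let $v(x,y)$ be $K$ or one of the $\partial_{y_j}K$, and let $I[v](y)$ be the flux \eqref{flux} with $r=f(y)$. Differentiating the left side of \eqref{flux} and transposing, we find that $\partial_jI[v]$ is the pairing of $\mathsf D_j\beta_f[v]$ with $h_f$. On the other hand, for $y$ near a given point, Green's formula gives
\[
I[v](y)=\int_{|x-y|>f(y)}\big(v\Delta(\chi h)-\chi h\Delta_xv\big)\,\D x,
\]
where $\chi(x)\in C_c^\infty(B(0,4))$ equals one near the balls $\overline{B(y,f(y))}$. By the equation, the integrand involves only $v$ and $\nabla_xv$. These are $W^{1,p}$ in $y$, locally uniformly in $x$, so we may differentiate:
\[
\partial_jI[v]=I[\partial_{y_j}v]+\int_{|x-y|=f(y)}(\omega_j+\partial_jf)\,h\,\Delta_xv\,\D S.
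\]
Here $I[\partial_{y_j}v]$ is defined by the volume integral. Let $F_j'$ be the coefficients of $\mathcal Q$. Using $\mathcal Q_yK=0$, we obtain \eqref{eqs} with
\begin{align*}
g_j&=f^{n-1}(\omega_j+\partial_jf)(\Delta_xK)_f,\\
g_0&=f^{n-1}\sum_j(\omega_j+\partial_jf)(\Delta_x\partial_{y_j}K)_f-\sum_jF_j'c_j-F_0'b.
\end{align*}
Now \eqref{errors} follows from Lemma \ref{radial} with $\rho=r=f(y)$.
\end{proof}

The next estimate plays the role of the angular estimate in \cite{OA1}. Put
\[
\nn b_s^2=\int\|b(y)\|_s^2\,f^{2-n}\,\D y.
\]

\begin{proposition}\label{weighted}
There are $\epsilon_0,C>0$, depending only on $n$, with the following property. Let $\psi$ be smooth on $\overline{B(0,2)}$, let $f=e^{-\psi}$, and suppose that, for some function $\Theta\geq1$,
\begin{equation}\label{psi}
\psi''\geq\mathrm{Id},\qquad|\partial^\alpha\psi|\leq\Theta^{|\alpha|}\quad(1\leq|\alpha|\leq4),\qquad f\Theta^3\leq\epsilon_0.
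\end{equation}
If $b,c,g,g_0$ are any functions supported in $|y|\leq1$ which satisfy \eqref{eqs} on $B(0,2)$, then
\begin{equation}\label{est}
\nn b_0+\nn{fc}_{-1}\leq C\big(\nn g_0+\nn{fg_0}_{-1}\big),
\end{equation}
provided that both sides are finite.
\end{proposition}

\begin{proof}
Put $\mathsf d_j=\partial_j-(\partial_j\psi)N$. The operators $\mathsf d_j$ and $f^{-1}P_j$ are the conjugates of $\partial_j$ and $P_j$ by $e^{\psi N}$. Hence
\[
\mathsf L:=\sum_j\mathsf D_j^2=\sum_j\mathsf d_j^2+2f^{-1}\sum_jP_j\mathsf d_j.
\]
In Steps 1 and 2 we prove that, for $b$ compactly supported in $B(0,2)$,
\begin{equation}\label{apriori}
\nn b_0+\nn{f\partial b}_{-1}\leq C\nn{f\mathsf Lb}_{-1}.
\end{equation}
At first $b$ is smooth and has finitely many non-zero components in the $\mathcal H_l$.

\textbf{Step 1.} Consider the metric $f^{-2}\D y^2$. Its sectional curvature on a plane $\Pi$, with projection $\pi$, is
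\[
-f^2\big(\tr_\Pi\psi''+|(1-\pi)\nabla\psi|^2\big)\leq-2f^2.
\]
We parametrize its unit sphere bundle by $(y,f\omega)$. In this proof, $\|\cdot\|$ and adjoints refer to the Liouville measure $f^{-n}\D y\,\D\omega$. The full horizontal gradient has the components
\[
\nabla_k=f\Big(\partial_k+\sum_j\partial_j\psi\,(\omega_k\partial_{\omega_j}-\omega_j\partial_{\omega_k})\Big).
\]
The geodesic vector field $\sum\omega_k\nabla_k$ splits as $X_++X_-$, where $X_+=f\sum\omega_j^+\mathsf d_j$ and $X_-=-X_+^*$. For a compactly supported $u_l$ of degree $l$, the Pestov identity \cite[Section 3]{PSU} reads
\[
(2l+n)\|X_+u_l\|^2-(2l+n-4)\|X_-u_l\|^2=\|\nabla u_l\|^2-(R\nabla^vu_l,\nabla^vu_l).
\]
Here $R$ is the curvature operator and $\nabla^v$ is the gradient in $\omega$. (We have added $\|X_+u_l\|^2+\|X_-u_l\|^2$ to both sides, since our $\nabla$ includes the geodesic direction.) The right side is at least $\|\nabla u_l\|^2+2l(l+n-2)\|fu_l\|^2$. For $l=0$, integration by parts gives
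\[
\|\nabla u_0\|^2=\int\big(|\partial u_0+(n-2)u_0\nabla\psi|^2+(n-2)\Delta\psi\,|u_0|^2\big)f^{2-n}\,\D y\,\D\omega\geq\|fu_0\|^2.
\]
Let $Y=X_+\gamma$ and $\gamma_l=2l+n-2$. Then $\|Yu_l\|=\gamma_l\|X_+u_l\|$ and $Y^*u_0=0$. For $l\geq1$ we have $\|Y^*u_l\|=(\gamma_l-2)\|X_-u_l\|$ and $(\gamma_l-2)^2\leq\gamma_l^2(\gamma_l-2)/(\gamma_l+2)$. Multiply the Pestov identity by $\gamma_l^2/(\gamma_l+2)$ and sum. For $u=\sum u_l$ this gives
\begin{equation}\label{positive}
\|Yu\|^2-\|Y^*u\|^2\geq c\,\mathcal E(u),\qquad\mathcal E(u):=\sum_l\big(\gamma_l\|\nabla u_l\|^2+\gamma_l^3\|fu_l\|^2\big).
\end{equation}

\textbf{Step 2.} Put $u=\gamma^{-1}b$ and $E=f^2\sum\mathsf d_j^2$. Then $\nn{f\mathsf Lb}_{-1}=\|(E+2Y)u\|$. Subtracting $\|(E+2Y)^*u\|^2$, we get
\begin{equation}\label{comm}
\|(E+2Y)u\|^2\geq4\big(\|Yu\|^2-\|Y^*u\|^2\big)+([E^*,E]u,u)+4\operatorname{Re}([E^*,Y]u,u).
\end{equation}
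In degree $l$ we have
\begin{gather*}
E_l=f^2(\partial-l\nabla\psi)^2,\qquad E_l^*=f^2\big(\partial+(l+n-2)\nabla\psi\big)^2,\\
E_l^*-E_l=\gamma_lf^2\big(2\nabla\psi\cdot\partial+\Delta\psi+(n-2)|\nabla\psi|^2\big).
\end{gather*}
The two commutators act on $u_l$ as
\[
[E_l^*-E_l,E_l]\qquad\text{and}\qquad\gamma_l\sum_j\omega_j^+\big((E^*_{l+1}-E_l^*)f\mathsf d_j+[E_l^*,f\mathsf d_j]\big).
\]
They are therefore fixed linear combinations of terms
\[
f^4l^i\Psi_{4-|\alpha|}\partial^\alpha\quad\text{and}\quad f^3l^i\Psi_{3-|\alpha|}\omega_j^+\partial^\alpha,\qquad|\alpha|\leq2,\quad i+|\alpha|\leq3,
\]
where $\Psi_k$ is a product of derivatives of $\psi$ of total order $k$. Integrate by parts once when $|\alpha|=2$, and use $f\Theta\leq1$. The last two terms of \eqref{comm} are then bounded in absolute value by
\[
C\sum_l\int f\Theta\big(\gamma_l\|f\partial u_l\|_0^2+\Theta^2\gamma_l^3\|fu_l\|_0^2\big)f^{-n}\,\D y.
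\]
For each $y$ we have $\|f\partial u_l\|_0\leq\|\nabla u_l\|_0+C\Theta\gamma_l\|fu_l\|_0$, so this is at most $C\epsilon_0\mathcal E(u)$. For small $\epsilon_0$, \eqref{positive} and \eqref{comm} give $\mathcal E(u)\leq C\nn{f\mathsf Lb}_{-1}^2$. The same bound for $f\partial u_l$ shows that the left side of \eqref{apriori} is at most $C\mathcal E(u)^{1/2}$.

The estimate extends to all compactly supported $b$ for which both sides are finite. If $b$ has finitely many components, they lie in $H^2$ by ellipticity, and we mollify. In general we apply \eqref{apriori} to $\vartheta(N/k)b$, where $\vartheta\in C_c^\infty(\R)$ equals one on $[0,1]$. The commutators $[P_j,\vartheta(N/k)]$ are uniformly bounded on $H^{-1}$ and vanish in degrees below $k-1$. Since $\nn{\mathsf d_jb}_{-1}<\infty$, their contribution tends to zero as $k\to\infty$.

\textbf{Step 3.} By \eqref{eqs}, $\nn{f\partial b}_{-1}$ is finite and $\mathsf Lb=g_0+\sum\mathsf D_jg_j$. In each degree solve
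\[
(\Delta-\gamma^2f^{-2})v=\sum_j\partial_jg_j,\qquad v\in H_0^1(B(0,2)).
\]
Testing with $\bar vf^{2-n}$ and using $f\Theta\leq\epsilon_0$, we get $\nn{\partial v}_0+\nn{f^{-1}v}_1\leq C\nn g_0$. Fix $\chi\in C_c^\infty(B(0,2))$ equal to one near $\overline{B(0,1)}$. Then
\[
\mathsf L(b-\chi v)=g_0+\sum_j(\mathsf D_j-\partial_j)g_j-\chi\gamma^2f^{-2}v-[\Delta,\chi]v-(\mathsf L-\Delta)(\chi v).
\]
The operators $f(\mathsf D_j-\partial_j)$ are uniformly bounded from $L^2$ to $H^{-1}$ on the sphere. Moreover $\|f(\mathsf L-\Delta)w\|_{-1}\leq C(\|\partial w\|_0+\|f^{-1}w\|_1)$. Hence $\nn{f\mathsf L(b-\chi v)}_{-1}$ is bounded by the right side of \eqref{est}. Applying \eqref{apriori} to $b-\chi v$, we get the same bound for $\nn b_0+\nn{f\partial b}_{-1}$. Finally $c_j=\mathsf D_jb-g_j$, which proves \eqref{est}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
It remains to bound the order of $K$ near $0$.

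\textbf{Step 1.} We show that the order is finite. Let $\chi\in C_c^\infty(B(0,1))$ equal one on $B(0,\frac12)$. Choose $h\in(0,1)$ such that $y_n\geq3h$ on $\Sigma\cap\supp\nabla\chi$. For $\lambda\geq1$ put
\begin{gather*}
\psi=\Lambda+|y|^2+\vartheta(y_n-h),\\
\vartheta(s)=\lambda(R-s)=\frac1{R+s},\qquad R=\sqrt{s^2+\lambda^{-1}}.
\end{gather*}
We have $\vartheta'=-\vartheta/R$, $\vartheta''=R^{-3}$ and $R^{-1}\leq2\vartheta$, so $|\vartheta^{(k)}|\leq C_k\vartheta^{k+1}$. Thus \eqref{psi} holds with $\Theta=C(1+\vartheta)^2$, if $\Lambda$ is a large constant independent of $\lambda$. Also $f\geq e^{-C\lambda}$ on $B(0,2)$.

Let $b,c$ be the moments of $K$ for this $f$, and let $y\in\supp\nabla\chi$. If $y_n\geq2h$, then $\vartheta\leq1/(2h)$, so $f(y)$ is bounded below and $b(y),c(y)$ are bounded. Otherwise $y$ lies in a fixed compact set disjoint from $\Sigma$, near which $K$ has finite order. In both cases $\|b(y)\|_0+\|c(y)\|_0\leq e^{C\lambda}$.

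The functions $\chi b,\chi c$ satisfy \eqref{eqs} with the sources $\chi g+b\nabla\chi$ and $\chi g_0+c\cdot\nabla\chi$. By \eqref{errors} and \eqref{est},
\[
\nn{\chi b}_0+\nn{f\chi c}_{-1}\leq C\epsilon\big(\nn{\chi b}_0+\nn{f\chi c}_{-1}\big)+e^{C'\lambda}.
\]
Here $C$ depends only on $n$ and $d$, and $C'$ is independent of $\lambda$. The left side is finite for each $\lambda$, because $f$ is positive. We fix $\epsilon$ so that $C\epsilon\leq\frac12$, and obtain $\nn{\chi b}_0\leq2e^{C'\lambda}$.

For $|y|<h/2$ we have $f(y)\leq e^{-h\lambda}$. Apply Lemma \ref{radial} with $\rho=f(y)$ and $r=e^{-h\lambda}$. For all small $r$ this gives
\[
\int_{|y|<h/2}\int_{\mathbb S^{n-1}}|K(y+r\omega,y)|^2\,\D\omega\,\D y\leq r^{-C''}.
\]
By interior estimates, $K$ has finite order near $0$.

\textbf{Step 2.} Suppose that $K$ has order at most $l+\frac12$ near $0$, for an integer $l>l_0$. We show that it has order at most $l-\frac12$ in a smaller neighbourhood. Finitely many repetitions then prove the theorem.

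Now take $f$ equal to a constant $r$. Uniformly for $y$ near $0$ we have $\|b\|_0=O(r^{-l-1/2})$, and the right side of \eqref{ode} is $O(r^{1/2-l})$ in $L^2$. Integrate \eqref{ode} from $r=1$ in degrees below $l$, and from $r=0$ in degrees above $l$. In degree $l$ it shows that $r^lb_l$ converges as $r\to0$. The same argument applies to $\partial_{y_j}K$, with $l+1$ in place of $l$. We obtain, in $L^2(\mathbb S^{n-1})$,
\begin{equation}\label{leading}
r^lb=M(y)+O(r^{1/2}),\qquad r^{l+1}c_j=M_j(y)+O(r^{1/2}),
\end{equation}
where $M$ and $M_j$ are continuous, with values in $\mathcal H_l$ and $\mathcal H_{l+1}$. Since $l>l_0$, $M$ vanishes outside $\Sigma$.

Multiply the first equation in \eqref{eqs} by $r^{l+1}$ and let $r\to0$. This gives $M_j=P_jM$. By \eqref{errors}, both $\|r^lg\|_0$ and $\|r^{l+1}g_0\|_{-1}$ are then at most $C|M(y)|+o(1)$. The equations \eqref{eqs} also give
\[
\Delta b+2r^{-1}\sum_jP_j\partial_jb=g_0+\sum_j(\partial_j+r^{-1}P_j)g_j.
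\]
Multiply by $r^{l+1}$, take the component of degree $l+1$, and pass to the limit in distributions. We find that $\sum P_j\partial_jM$ is bounded, and
\begin{equation}\label{killing}
\Big|\sum_jP_j\partial_jM\Big|\leq C|M|\quad\text{a.e. near }0.
\end{equation}

Let $\zeta=\mu_1+\I\mu_2$, where $\mu_1,\mu_2\in\R^n$ are orthonormal. For $H\in\mathcal H_l$ we have $(\omega_j^+H)(\zeta)=\zeta_jH(\zeta)$. So the value of $\sum P_j\partial_jM$ at $\zeta$ is $(2l+n)\zeta\cdot\partial_yM(y,\zeta)$. Let $\phi=|y|^2-R_1y_n$. The operator $A=\zeta\cdot(\partial-\tau\nabla\phi)$ on $L^2(\R^n)$ satisfies $[A^*,A]=8\tau$, so for compactly supported $w$,
\[
8\tau\|e^{\tau\phi}w\|_{L^2}^2\leq\|e^{\tau\phi}\zeta\cdot\partial w\|_{L^2}^2.
\]
Apply this to $w=\chi_1M(\cdot,\zeta)$, where $\chi_1$ is a cutoff equal to one near $0$, and integrate over the pairs $(\mu_1,\mu_2)$. An element of $\mathcal H_l$ which vanishes at all such $\zeta$ is divisible by $|x|^2$, and so is zero. By equivalence of norms on $\mathcal H_l$ and \eqref{killing}, for large $\tau$,
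\[
\tau\|e^{\tau\phi}\chi_1M\|_{L^2}^2\leq C\|e^{\tau\phi}M\nabla\chi_1\|_{L^2}^2.
\]
Choose $R_1$ so that $\phi\leq-1$ on $\Sigma\cap\supp\nabla\chi_1$, and let $\tau\to\infty$. It follows that $M=0$ near $0$. There $\|b\|_0=O(r^{1/2-l})$ by \eqref{leading}. Lemma \ref{radial} with $\rho=r$ and interior estimates show that $K$ has order at most $l-\frac12$.
\end{proof}

\section{Proof of the main result}\label{proof}
Assume the hypotheses of Theorem \ref{main}, and write
\[
L=(-1)^m\Lc,\qquad\wt L=(-1)^m\wt\Lc,\qquad W=\wt L-L=\sum_{j=0}^{2m-1}w_j(x,\partial),
\]
where $w_j(x,\cdot)\in\Wc_m$ is homogeneous of degree $j$. We first show that $W$ can be extended by zero across $\Gamma$. We then pass to Green kernels and apply Theorem \ref{cont}.

\subsection{Construction of special solutions}
As is usual in boundary determination since \cite{KV}, we use oscillating functions concentrated near $\Gamma$. Let $(x',x_n)$ be boundary normal coordinates near a point of $\Gamma$. Fix $\xi'\neq0$, and let $\mu(x')$ be the length of $\xi'\cdot\D x'$ on $\partial\Omega$. Let $\eta(x')$ be smooth, with small support in $\Gamma$, and let $\chi(x_n)$ be a cutoff with small support which equals one near $0$.

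\begin{lemma}\label{special}
Let $0\leq a\leq m-1$. There are polynomials $a_k(x',s)$ in $s$, with smooth coefficients supported in $\supp\eta$ and with $a_0=\eta s^a$, such that
\[
u_\tau=\chi(x_n)e^{\I\tau\xi'\cdot x'-\tau\mu x_n}\sum_{k=0}^{2m-1}\tau^{-k}a_k(x',\tau x_n)
\]
satisfies $|Lu_\tau|\leq Ce^{-c\tau x_n}$ for $\tau\geq1$, with $c>0$. The same holds for $\wt L^t$.
\end{lemma}

\begin{proof}
Put $s=\tau x_n$ and expand the coefficients of the terms of positive order by Taylor's formula in $x_n$. The coefficient of $\tau^{2m-k}$ in $Lu_\tau$ vanishes if $(\partial_s^2-2\mu\partial_s)^ma_k$ equals a polynomial determined by $a_0,\dots,a_{k-1}$. For $k=0$ this polynomial is zero, and $a_0$ is a solution. The other equations can be solved because $\partial_s^2-2\mu\partial_s$ is surjective on polynomials. The remaining terms, including the one with the potential, are $O(e^{-c\tau x_n})$.
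\end{proof}

\subsection{The integral identity}
Let $Lu=0$ and $\wt L\wt u=0$ in $\Omega$, with the same Navier data, supported in $\Gamma$. Then $z=u-\wt u$ belongs to $\mathcal D(\Omega)$ and $\wt Lz=Wu$. Since $\mathcal N_\Gamma=\wt{\mathcal N}_\Gamma$, all derivatives of $z$ of order at most $2m-1$ vanish on $\Gamma$. Hence
\begin{equation}\label{identity}
\int_\Omega(Wu)\,v\,\D x=\int_\Omega z\,\wt L^tv\,\D x,\qquad\|z\|_{H^{2m}}\leq C\|Wu\|_{L^2},
\end{equation}
for every $v\in C^\infty(\overline\Omega)$ which vanishes near $\partial\Omega\setminus\Gamma$.

\begin{proposition}\label{boundary}
Near each point of $\Gamma$, the coefficients of $w_j$ are $O(x_n^j)$.
\end{proposition}

\begin{proof}
Suppose that $w_j=O(x_n^{j-k})$ near each point of $\Gamma$ for all $j\geq k$, where $k\geq1$. This is trivial for $k=2m-1$. We show that it then holds for $k-1$. Since $w_j$ is smooth for $j\geq1$, it suffices to show that the boundary values $\pi_j$ of $x_n^{k-j}w_j$, $j\geq k$, vanish on $\Gamma$.

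Take $u_\tau$ from Lemma \ref{special}. Take $v_\tau$ likewise for $\wt L^t$, with $-\xi'$ in place of $\xi'$ and $b$ in place of $a$. Let $u$ solve $Lu=0$ with the Navier data of $u_\tau$. Then $\|u-u_\tau\|_{H^{2m}}=O(\tau^{-1/2})$ and $\|Wu\|_{L^2}=O(\tau^{k-1/2})$. By \eqref{identity} and Hardy's inequality,
\[
\Big|\int_\Omega(Wu)v_\tau\,\D x\Big|\leq C\|z\|_{H^1}\|x_n\wt L^tv_\tau\|_{L^2}=O(\tau^{k-2}).
\]
Replacing $u$ by $u_\tau$ changes the integral by $O(\tau^{-1})$. Hence $\tau^{1-k}\int(Wu_\tau)v_\tau\,\D x\to0$. We compute this limit with the substitution $s=\tau x_n$, and then vary $\eta$. At each point of $\Gamma$, in Cartesian coordinates with inner normal $e_n$, we get
\begin{equation}\label{halfline}
\int_0^\infty s^be^{-|\xi'|s}\sum_{j\geq k}s^{j-k}\,\pi_j(\I\xi',\partial_s)\big(s^ae^{-|\xi'|s}\big)\,\D s=0
\end{equation}
for all $\xi'\neq0$ and $0\leq a,b\leq m-1$.

We claim that $|\xi|^{2a}$ divides every $\pi_j$, for $0\leq a\leq m$. Suppose that $\pi_j=|\xi|^{2a}\pi_j'$ for all $j$, with $a\leq m-1$. Put $\zeta=(\I\xi',-|\xi'|)$, so that $\zeta\cdot\zeta=0$. Since
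\[
(\partial_s^2-|\xi'|^2)^a\big(s^ae^{-|\xi'|s}\big)=a!\,(-2|\xi'|)^ae^{-|\xi'|s},
\]
\eqref{halfline} says that $\sum_js^{j-k}\pi_j'(\zeta)$ is orthogonal to the polynomials of degree at most $m-1$, for the weight $e^{-2|\xi'|s}$. As $\pi_j\in\Wc_m$, only indices with $\max(k,2a)\leq j\leq m+a$ contribute, and there are at most $m$ of these. So the sum is a non-negative power of $s$ times a polynomial of degree at most $m-1$. Testing against the complex conjugate of that polynomial gives $\pi_j'(\zeta)=0$ for all $j$.

Divide $\pi_j'$ by $|\xi|^2$, with remainder $r_0(\xi')+r_1(\xi')\xi_n$. Then $r_0(\I\xi')=|\xi'|r_1(\I\xi')$. Since $n-1\geq2$, the function $|\xi'|$ is not rational, so $r_0=r_1=0$. This proves the claim by induction. Finally $\deg\pi_j<2m$, so $\pi_j=0$.
\end{proof}

\subsection{The Green kernels}
Push a small piece of $\partial\Omega$, compactly contained in $\Gamma$, outwards along the graph of a bump function. This gives a smooth bounded connected domain $\Omega_e\supset\Omega$. Choose balls $B_0,B_1$ whose closures are disjoint and lie in $\Omega_e\setminus\overline\Omega$. Extend $L$ to an admissible operator on $\Omega_e$ with $L=\Delta^m$ on $B_0$, and set $\wt L=L$ on $\Omega_e\setminus\Omega$. By Proposition \ref{boundary}, $\wt L$ is admissible on $\Omega_e$. Let $O=\Omega_e\setminus\overline{B_1}$. This set is connected and contains $\Omega$.

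\begin{lemma}\label{green}
There are bounded operators $\mathcal G,\wt{\mathcal G}:L^2(O)\to H^{2m}(O)$ with the following properties. We have $L\mathcal Gg=g$ for all $g$, and $\mathcal GLu=u$ for all compactly supported $u\in H^{2m}(O)$. The same holds for $\wt L$ and $\wt{\mathcal G}$. If $g$ is supported in $B_0$, then $\mathcal Gg=\wt{\mathcal G}g$ on $B_0$.
\end{lemma}

\begin{proof}
The operator $L:\mathcal D(\Omega_e)\to L^2(\Omega_e)$ is Fredholm of index zero. Let $u_1,\dots,u_k$ be a basis of its kernel, and let $v_1,\dots,v_k$ be a basis of the annihilator of its range under the bilinear pairing. Then $L^tv_i=0$. By unique continuation, both families are linearly independent on $B_1$. Put
\[
Su=1_{B_1}\sum_i\Big(\int_{B_1}u\,\overline{u_i}\,\D x\Big)\overline{v_i}.
\]
If $(L+S)u=0$, then pairing with the $v_i$ shows that all the integrals in $Su$ vanish. So $Lu=0$ and $u$ is orthogonal to the kernel on $B_1$, which gives $u=0$. Thus $L+S$ is invertible.

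Suppose that $u\in\mathcal D(\Omega_e)$ and that $g=(L+S)u$ vanishes in $\Omega$. The Navier data of $u$ on $\partial\Omega$ are supported in $\Gamma$. Replace $u$ in $\Omega$ by the solution of $\wt L\wt u=0$ with the same Navier data. The difference has zero Navier data, and its derivatives of order at most $2m-1$ vanish on $\Gamma$. So the resulting function $\wt u$ lies in $\mathcal D(\Omega_e)$ and solves $(\wt L+S)\wt u=g$. The same replacement works with $L$ and $\wt L$ interchanged. Taking $g=0$, we see that $\wt L+S$ is injective, hence invertible. The restrictions to $O$ of the two inverses have the required properties.
\end{proof}

\begin{lemma}\label{kernel}
Let $G(x,y)$ be the kernel of $\mathcal G$, so that $\mathcal Gg(y)=\int G(x,y)g(x)\,\D x$ for $y\notin\supp g$. Then $L_x^tG=L_yG=0$ on $O^{(2)}$, and $J_xJ_yG$ is a product solution for $\mathcal P_{L^t}$ and $\mathcal P_L$, of order at most $m-\frac12$ on $O$. The corresponding statement holds for the kernel $\wt G$ of $\wt{\mathcal G}$.
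\end{lemma}

\begin{proof}
Let $B',B''$ be balls with disjoint closures in $O$. By interior estimates, $\mathcal G$ is bounded from $L^2(B')$ to $C^{2m-1}(\overline{B''})$. So $G(\cdot,y)\in L^2(B')$ is a $C^{2m-2}$ function of $y\in B''$. The identity $\mathcal GLu=u$ gives $L_x^tG=0$, and hence $J_xJ_yG$ is continuous. Each component of $v\mapsto Jv(x)$ is a bounded functional on the $L^2(B')$ solutions of $L^tv=0$. Thus each component of $J_xG(x,\cdot)$ has the form $\mathcal Gg$ with $g\in L^2(B')$, and is annihilated by $L$ on $B''$. By Lemma \ref{system}(a), $J_xJ_yG$ is a product solution.

Let $\Phi$ be the radial fundamental solution of $\Delta^m$. On $B_0\times B_0$ the distribution $G-\Phi(x-y)$ is annihilated by the elliptic operator $\Delta_x^m+\Delta_y^m$, so it is smooth. A component $\partial_x^\alpha\Delta_x^k\partial_y^{\alpha'}\Delta_y^{k'}\Phi(x-y)$ of $J_xJ_y\Phi$ vanishes off the diagonal if $k+k'\geq m$. Otherwise it involves at most $3m-3$ derivatives, so it is $O(r^{3-m-n}|\log r|)$ as $r=|x-y|\to0$. Thus the order on $B_0$ is at most $m-\frac12$.

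Let $U$ be the open set of points near which this bound on the order holds. Suppose that $U\neq O$. Take a point of $U$ very close to $O\cap\partial U$, and the largest ball $B_*\subset U$ centred there. Then $\partial B_*$ contains a point $x_0\in O\setminus U$. Apply Theorem \ref{cont} with $l_0=m-1$. The extension equals $J_xJ_yG$ by unique continuation, so $x_0\in U$, a contradiction.
\end{proof}

\subsection{Recovering the coefficients}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1.} Fix $x_*\in B_0$. The function $G(x_*,\cdot)$ differs from $\Phi(x_*-\cdot)$ by a smooth function on $B_0$, so it is not identically zero. By unique continuation it is non-zero on a dense subset of $O$. Call an open subset of $O$ \emph{matched} if it carries a nowhere vanishing $t\in W^{2m,\infty}_{\rm loc}$ such that
\begin{equation}\label{match}
\wt L\circ t=tL,\qquad\wt G(x_*,y)=t(y)G(x_*,y)\quad(y\neq x_*).
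\end{equation}
The second condition determines $t$, so the union of all matched sets is matched. By Lemma \ref{green}, $B_0$ is matched, with $t=1$. Let $U$ be the component of the union which contains $B_0$. On $U^{(2)}$,
\[
t(y)G(x,y)=t(x)\wt G(x,y).
\]
Indeed, both sides are annihilated by $L^t_x$ and $\wt L_y$, and they agree on $B_0^{(2)}$.

Suppose that $U\neq O$. As above, there is a ball $B_*\subset U$ whose boundary contains a point $x_0\in O\setminus U$. For $x\neq y$ define the mixed kernel
\[
H(x,y)=\begin{cases}t(y)G(x,y),&y\in B_*,\\ t(x)\wt G(x,y),&x\in B_*.\end{cases}
\]
By Leibniz' rule, $J(tv)$ is a continuous matrix times $Jv$. So Lemma \ref{kernel} shows that $J_xJ_yH$ is a product solution for $\mathcal P_{L^t}$ and $\mathcal P_{\wt L}$, of order at most $m-\frac12$ on $B_*$. Theorem \ref{cont} extends it to $B^{(2)}$, for a ball $B\subset O\setminus\{x_*\}$ centred at $x_0$. Apply Lemma \ref{system}(b) in each variable, and call the first entry of the extension $H$ again. The extension is then $J_xJ_yH$, and locally uniformly on $B$,
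\begin{equation}\label{H}
L_x^tH=\wt L_yH=0,\qquad J_xJ_yH=O\big(|x-y|^{\frac52-n-m}\big)\qquad(x\neq y).
\end{equation}

Let $Lu=0$ near $y\in B$. Define
\[
Tu(y)=\int H(x,y)\,L(\chi u)(x)\,\D x,
\]
where $\chi$ is a cutoff with small support which equals one near $y$. By \eqref{H}, $Tu(y)$ does not depend on $\chi$, and $\wt LTu=0$. For $y\in B_*$ we have $Tu(y)=t(y)\mathcal GL(\chi u)(y)=t(y)u(y)$.

\textbf{Step 2.} We show that
\begin{equation}\label{jets}
Ju(y)=0\quad\Longrightarrow\quad JTu(y)=0.
\end{equation}
For $0\leq w\leq m$, let $[u]_w$ be the sum of the $|\partial^\alpha\Delta^ku|$ with $|\alpha|+k\leq w$ and $k\leq m-1$. We can write
\begin{equation}\label{form}
vLu-uL^tv=\operatorname{div}\mathcal B(u,v),\qquad|\mathcal B(u,v)|\leq C\sum_{w=0}^m[u]_w[v]_{m-w}.
\end{equation}
To see this, consider a term $a\partial^\alpha\Delta^k$ of $L$, with $|\alpha|+k\leq m$. Moving $\partial^\alpha$ onto $av$ produces terms $\partial^{\alpha'}(av)\,\partial^{\alpha''}\Delta^ku$ with $|\alpha'|+|\alpha''|=|\alpha|-1$. Moving the Laplacians produces, up to sign,
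\[
\Delta^i\partial^\alpha(av)\,\nabla\Delta^{k-1-i}u-\nabla\Delta^i\partial^\alpha(av)\,\Delta^{k-1-i}u,\qquad0\leq i<k.
\]
All these terms satisfy the bound in \eqref{form}.

Let $Ju(y)=0$ and $r=|x-y|$. Since $[u]_m$ is bounded, integration along rays from $y$ gives
\begin{equation}\label{vanishing}
[u]_w=O(r^{m-w}),\qquad0\leq w\leq m.
\end{equation}
Let $v$ be a component of $J_yH(\cdot,y)$. Then $[v]_w=O(r^{\frac32-n-w})$ for $0\leq w\leq m$. For $w=m-1$ this is \eqref{H}. For $w=m$ it follows from the interior gradient estimate for $Jv$. For smaller $w$ it follows by integrating inwards along rays, since all the exponents are negative. Hence $\mathcal B(u,v)=O(r^{\frac32-n})$. By \eqref{form}, for every small $r$ the corresponding component of $JTu(y)$ equals
\[
-\int_{|x-y|=r}\mathcal B(u,v)\cdot\frac{x-y}r\,\D S=O(r^{1/2}).
\]
Letting $r\to0$ proves \eqref{jets}.

\textbf{Step 3.} We show that $T$ is multiplication by a function. By Lemma \ref{system}(c), near each point there are finitely many solutions whose jets of order $2m-1$ form a basis at all nearby points. Together with \eqref{jets}, this shows that
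\[
Tu(y)=p_y(\partial)u(y)
\]
for a unique $p_y\in\Wc_{m-1}$, which depends continuously on $y\in B$.

Let $w\geq0$ be the least integer such that $p_y\in\Wc_w$ for all $y\in B$, and suppose that $w\geq1$. Choose $y_0$ with $p:=p_{y_0}\notin\Wc_{w-1}$. Let $u$ be a solution with $Ju(y_0)=0$, and put $r=|y-y_0|$. By \eqref{jets}, $Tu=O(r^m)$. By \eqref{vanishing} and continuity, $(p_y-p)(\partial)u(y)=o(r^{m-w})$. Therefore $p(\partial)u=o(r^{m-w})$. The polynomial $\xi_1^{m-w}p$ has degree at most $m+w\leq2m-1$, and $u\in C^{2m-1}$, so
\[
\partial_1^{m-w}p(\partial)u(y_0)=0\qquad\text{whenever }Ju(y_0)=0.
\]
By Lemma \ref{system}(c), this means that $\xi_1^{m-w}p\in\Wc_{m-1}$. Now \eqref{cancel} gives $p\in\Wc_{w-1}$, a contradiction. Hence $w=0$, and $Tu=t_1u$ for a continuous function $t_1$ on $B$. On $B\cap B_*$ we have $t_1=t$.

\textbf{Step 4.} Locally $t_1=Tu/u$ for a non-vanishing solution $u$, so $t_1\in W^{2m,p}_{\rm loc}$. The operator $\wt L\circ t_1-t_1L$ has order at most $2m-1$. It annihilates the solutions whose jets form a basis, so it is zero. Write the symbols of the terms of order $2m-1$ in $L$ and $\wt L$ as $(V\cdot\xi)|\xi|^{2m-2}$ and $(\wt V\cdot\xi)|\xi|^{2m-2}$. Comparing terms of this order gives
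\begin{equation}\label{gauge}
2m\nabla t_1=t_1(V-\wt V).
\end{equation}
Thus $t_1\in W^{2m,\infty}_{\rm loc}(B)$, and $t_1$ vanishes nowhere, because it is non-zero on $B\cap B_*$. The function $\wt G(x_*,\cdot)-t_1G(x_*,\cdot)$ is annihilated by $\wt L$ on $B$ and vanishes on $B\cap B_*$, so it is zero. Hence $B$ is matched, contrary to $x_0\notin U$.

We conclude that $U=O$, so \eqref{match} gives $\wt\Lc=t\Lc t^{-1}$ in $\Omega$. The function $t$ satisfies \eqref{gauge} in $\Omega$, where $V-\wt V$ is smooth up to the boundary. Therefore $t$ extends to a nowhere vanishing function in $C^\infty(\overline\Omega)$. If $A^{2m-1}=\wt A^{2m-1}$, then $V=\wt V$, so $t$ is constant and $\wt\Lc=\Lc$. Since the tensors are symmetric, $A^j=\wt A^j$ for all $j$, and $q=\wt q$ almost everywhere.
\end{proof}

\end{document}
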